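# Noether's Theorem for Finite Quantum Symmetries of Noncommutative Algebras in Positive Characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Noether's finiteness theorem in characteristic $p>0$ for an arbitrary finite dimensional Hopf algebra acting on a finitely generated algebra that is finite over its center. We also prove it for commutative algebras in an arbitrary braided finite tensor category. This settles, in positive characteristic, the integrality problem for the quantum commutative algebras of Cohen and Westreich. Finally, we show that every Noetherian PI Hopf algebra over $\overline{\mathbb F}_p$ is finite over its center, which answers a question of Brown over the only algebraically closed fields where the answer can be positive. All three results come from one criterion for finiteness over the center, which is proved by taking Frobenius powers.

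## 1. Introduction

**1.1.** Throughout, $k$ is an algebraically closed field. An algebra is *affine* if it is finitely generated and *PI* if it satisfies a polynomial identity. It is *finite* over a subalgebra if it is a finitely generated module over that subalgebra. For rings, Noetherian means left and right Noetherian. Our conventions on tensor categories follow [EGNO].

Let $H$ be a finite dimensional Hopf algebra. An *$H$-module algebra* is an algebra $A$ whose multiplication and unit are maps of $H$-modules. We write $A^H$ for its invariants, $Z(A)$ for its center, and $Z(A)^H$ for their intersection. When $H$ is not cocommutative, $Z(A)$ need not be stable under $H$. So the invariant theory of $A$ does not reduce to that of its center.

More generally, let $\mathcal C$ be a finite tensor category and let $A$ be an algebra in the ind-completion $\mathcal C^{\mathrm{ind}}$. Put $A^{\mathrm{inv}}=\mathrm{Hom}(\mathbf 1,A)$. We call $A$ *finitely generated* if it is generated by a subobject of finite length. If $\mathcal C$ has a braiding $c$, then $A$ is *commutative* if its multiplication satisfies $m\circ c=m$.

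**Example 1.1.**

(a) If $H$ is quasitriangular, the commutative algebras in $(\mathrm{Rep}\,H)^{\mathrm{ind}}$ are the *quantum commutative* algebras of Cohen and Westreich [CW].

(b) Taking $H$ to be a Drinfeld double gives the braided commutative Yetter–Drinfeld algebras over any finite dimensional Hopf algebra.

**1.2.** Noether proved that an affine commutative algebra is finite over the invariants of a finite group, and that these invariants are affine. Extending this theorem to Hopf algebra actions is a long-standing problem; see [Mo, Chapter 4] and the survey [Sk4].

For commutative $A$, the theorem holds when $H$ is cocommutative [DG]. Zhu [Z] showed that it can fail in characteristic $0$, and Skryabin [Sk1] proved it for all $H$ in characteristic $p$.

For noncommutative $A$, the known results carry further hypotheses. Etingof [Et] proved integrality over $Z(A)^H$ for orders in semisimple algebras, assuming that the central subalgebra is integrally closed or that the order is projective over it. Eryashkin [Er1, Er2] obtained results of this kind for $H$-semiprime algebras and treated semisimple cosemisimple $H$. In characteristic $p$ he reduced the question to the coradical of $H$, which settles it for pointed $H$.

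Cohen and Westreich [CW] raised the integrality problem for quantum commutative algebras. With Zhu [CWZ], they solved it for semisimple triangular $H$ in characteristic $0$ or large characteristic.

Venkatesh [V] proved the Hilbert basis theorem and Noether's theorem in symmetric finite tensor categories that fiber over the Verlinde category $\mathrm{Ver}_p$, or over a characteristic $2$ analogue of supervector spaces. The tools for all symmetric finite tensor categories have recently become available. Such categories fiber over higher Verlinde categories [CF, OAI], and these are geometrically reductive [C] and maximally nilpotent [CFNO]. This approach depends on symmetric fiber functors, so it does not apply to braided categories.

**1.3.** Our first result removes all conditions on $H$, together with the semiprimeness, normality and projectivity conditions on $A$.

**Theorem 1.2.** *Let $\mathrm{char}\,k=p>0$. Let $H$ be a finite dimensional Hopf algebra, and let $A$ be an affine $H$-module algebra that is finite over its center. Then $Z(A)^H$ is affine and $A$ is finite over $Z(A)^H$. In particular, $A^H$ is affine and Noetherian, and $A$ is finite over $A^H$ on both sides.*

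For braided commutative algebras, no assumption on the center is needed.

**Theorem 1.3.** *Let $\mathcal C$ be a braided finite tensor category and let $A$ be a finitely generated commutative algebra in $\mathcal C^{\mathrm{ind}}$.*

*(a) In any characteristic, every finitely generated $A$-module is Noetherian.*

*(b) If $\mathrm{char}\,k=p>0$, then $A^{\mathrm{inv}}$ is affine and $A$ is a finitely generated $A^{\mathrm{inv}}$-module.*

Every element of an $H$-module algebra lies in an affine $H$-stable subalgebra. We therefore obtain the following.

**Corollary 1.4.** *In positive characteristic, every quantum commutative algebra over a finite dimensional quasitriangular Hopf algebra is integral over its invariants.*

**Remark 1.5.** Theorems 1.2 and 1.3(b) are false in characteristic $0$. The superalgebra $\mathbb C[x]\otimes\Lambda(y,z)$ with the odd derivation $y\,\partial_x$, discussed in [V, §1.4], is a counterexample to both. There $H$ is Sweedler's four dimensional Hopf algebra.

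**1.4.** Our next result concerns the adjoint action of an infinite dimensional Hopf algebra on itself, whose invariants form the center. Brown asked whether a Noetherian PI Hopf algebra is finite over its center, and whether, in the affine case, some power of its antipode is inner [Br, Questions C(i) and I]; see also [Go].

Both answers are positive for affine Hopf algebras of finite global dimension (see [Br, Go]). An example of Gelaki and Letzter [GL] shows that the first answer is negative in general.

**Theorem 1.6.** *Let $H$ be a Noetherian PI Hopf algebra over $k=\overline{\mathbb F}_p$. Then:*

*(a) $H$ is finite over its center;*

*(b) some power of the antipode is an inner automorphism;*

*(c) every finite dimensional $H$-module factors through a finite dimensional quotient Hopf algebra.*

**Remark 1.7.** Part (a) fails over every other algebraically closed field. Such a field contains an element $\lambda$ of infinite multiplicative order. Let $F$ be Sweedler's algebra in characteristic $0$, and let $F=k[x]/(x^p)$ with $x$ primitive in characteristic $p$. Let a generator $t$ of $\mathbb Z$ act on $F$ by scaling the nilpotent generator by $\lambda$.

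Then $F\rtimes k\mathbb Z$ is an affine Noetherian PI Hopf algebra. Each one dimensional module with $t=\mu$ has a nonsplit extension by one with $t=\lambda\mu$. So infinitely many simple modules share a central character, and the algebra is not finite over its center.

**1.5.** Let $R$ be an affine PI algebra. A *block* of $R$ is a class of simple modules for the equivalence relation generated by $\mathrm{Ext}^1_R(S,T)\neq0$. We say that $R$ has *bounded blocks* if the cardinalities of its blocks have a common finite bound. The theorems above rest on the following criterion.

**Theorem 1.8.** *Let $\mathrm{char}\,k=p>0$. An affine Noetherian PI algebra is finite over its center if and only if it has bounded blocks.*

The strategy comes from [V, §§5–6]. There, a coaction fails to preserve the classical part of an algebra only by nilpotent terms. Frobenius powers remove these terms, and the quotient theorem for finite group schemes finishes the proof.

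In our setting the classical part is the center of a trace ring. No group scheme acts on it, but its spectrum carries a finite equivalence relation, so Kollár's theorem [K] can replace the one for group schemes. The functions on the quotient are central up to nilpotent errors, which Frobenius powers again remove. The relations between blocks, centers and trace rings that we use go back to Müller [Mu] and to Braun and Warfield [BW].

Section 2 collects the results that we quote and introduces orbits of simple modules. Section 3 proves Theorem 1.8. Sections 4, 5 and 6 verify its hypothesis in the three situations above.

## 2. Preliminaries

**2.1.** Let $R$ be an affine PI algebra. We use the following facts. Unless another source is given, they are in [MR, Chapters 10 and 13].

**(P1)** The simple $R$-modules are finite dimensional, of bounded dimension. The Jacobson radical of $R$ is nilpotent [Bra] and is the intersection of the finitely many minimal primes. For a prime $\mathfrak p$, the quotient ring of $R/\mathfrak p$ is a central localization. It is central simple over a finitely generated field $Z_{\mathfrak p}$, whose transcendence degree is the classical Krull dimension of $R/\mathfrak p$.

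**(P2)** If $R\ne0$ is semiprime, every nonzero ideal contains a nonzero central element. Moreover, $R[c^{-1}]$ is an Azumaya algebra for some central $c\neq0$.

**(P3)** If $R$ is prime and Noetherian, its trace ring $\widetilde R\supseteq R$ is affine and finite over its center. It is generated as an $R$-module by finitely many central elements.

**(P4)** (Lying over.) Suppose that $R'\supseteq R$ is generated as an $R$-module by finitely many central elements. Then the simple $R$-modules are exactly the restrictions of the simple $R'$-modules.

**(P5)** If $R$ is finite over a central subalgebra $D$, then $D$ is affine (Artin–Tate). If $D=Z(R)$ and $\mathfrak m\subset D$ is maximal, then $R/\mathfrak mR$ has exactly one block [Mu], [BG, III.9].

**(P6)** Let $R$ be Noetherian and let $M$ be a finitely generated module. Then $R/\mathrm{ann}\,M$ embeds in a finite direct sum of copies of $M$. If $M_2\subseteq M_1\subseteq M$ and $\dim M_1/M_2<\infty$, there is a submodule $L$ of finite codimension with $L\cap M_1=M_2$. To see this, take $L$ maximal with this intersection and apply Jategaonkar's theorem that a finitely generated module with essential socle has finite length. See [J] and [GW, Chapter 9].

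**(P7)** If $R$ is Noetherian and $S$ is simple, then $\mathrm{Ext}^1_R(S,T)\ne0$ for only finitely many simple $T$ [St].

If $\Sigma$ is a union of blocks, every finite dimensional module $M$ has a canonical direct summand $M_\Sigma$ that contains exactly its composition factors from $\Sigma$. The functor $M\mapsto M_\Sigma$ is exact.

**2.2.** We need three results from algebraic geometry. Let $Y$ be a reduced affine scheme of finite type over $k$, identified with its set of closed points. A *finite correspondence* on $Y$ is a closed subset of $Y\times Y$ for which both projections to $Y$ are finite morphisms. Finite unions, transposes and composites of finite correspondences are finite correspondences.

**Theorem 2.1** (Kollár [K, Theorem 6]). *Let $\mathrm{char}\,k=p>0$, and let $\mathcal E$ be a finite correspondence on $Y$ that is an equivalence relation. Then $k[Y]$ is finite over the subalgebra of functions that are constant on the classes of $\mathcal E$.*

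**Lemma 2.2** (see [SP, Tag 0CNF]). *Let $C\subseteq C'$ be a finite extension of affine commutative algebras in characteristic $p$ that is injective on closed points. Then each $z\in C'$ satisfies $z^q\in C$ for some power $q$ of $p$.*

The third result is used only in Section 6. Let $\Omega\supset k$ be algebraically closed of infinite transcendence degree. Call three algebraically closed intermediate fields *collinear* if each is algebraic over the compositum of the other two.

**Theorem 2.3** (Hrushovski's group configuration theorem; see [Pi, Chapter 5, §4]). *Let $K_1,\dots,K_6$ be algebraically closed intermediate fields of transcendence degree at most $d$ over $k$. Suppose that $K_1K_2K_4$ has transcendence degree $3d$ and that the triples*
$$(K_1,K_2,K_3),\quad (K_3,K_4,K_6),\quad (K_1,K_5,K_6),\quad (K_2,K_4,K_5)$$
*are collinear. Then there are an algebraic group $G$ over $k$ and points $g,h\in G(\Omega)$ such that $K_1,K_2,K_3$ are the algebraic closures of $k(g),k(h),k(gh)$.*

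The theorem is often stated after an independent extension of the base field. This extension is unnecessary for algebraically closed $k$. Indeed, fix the complexity of the formulas defining the group and the three finite-to-finite relations. That they have the required generic properties is a first order condition on their coefficients, so the coefficients can be chosen in $k$.

**2.3.** Let $\mathcal C$ be a tensor category with finitely many simple objects and let $R$ be an affine PI algebra. An *action* of $\mathcal C$ on $R$-modules is a $k$-linear module category structure $(X,M)\mapsto X\triangleright M$ on the category of all left $R$-modules that is exact in each variable. We write $X^\vee$ for the left or right dual of $X$, whichever the adjunction in use requires.

The functor $X\triangleright-$ has adjoints of the form $X^\vee\triangleright-$ on both sides. Hence it commutes with sums and products, and
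$$X\triangleright M=B_X\otimes_RM,\qquad B_X=X\triangleright R.$$
The bimodule $B_X$ is finitely generated on the left, because $\mathrm{Hom}_R(B_X,-)$ is exact and commutes with sums. It is finitely generated on the right, because $B_X\otimes_R-$ commutes with products.

For a simple module $S$, define its *orbit* $\mathcal O(S)$ as the set of composition factors of the modules $X\triangleright S$, for $X\in\mathcal C$. It suffices to use simple $X$, so by (P1) the orbits have bounded cardinality. Clearly $S\in\mathcal O(S)$, and $T\in\mathcal O(S)$ implies $\mathcal O(T)\subseteq\mathcal O(S)$. Versions of the next lemma appear in [Sk3] for Hopf algebra actions and in [EGNO, §7.6] for exact module categories.

**Lemma 2.4.** *The orbits partition the set of simple $R$-modules.*

*Proof.* By [EGNO, Propositions 3.3.6 and 4.5.4], the real Grothendieck ring of $\mathcal C$ contains an idempotent in which every simple object has positive coefficient, namely the normalized regular element. Let $e$ be its matrix on the span of $\mathcal O(S)$. The entries of $e$ are nonnegative, and $e_{TU}>0$ exactly when $T\in\mathcal O(U)$.

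Suppose that $T\in\mathcal O(S)$ but $S\notin\mathcal O(T)$. With respect to $\mathcal O(T)$ and its complement,
$$e=\begin{pmatrix}e_1&f\\0&e_2\end{pmatrix}.$$
The equation $e^2=e$ gives $e_1^2=e_1$ and $e_1f+fe_2=f$, so $e_1fe_2=0$. But the $(T,S)$ entry of $e_1fe_2$ is at least $e_{TT}e_{TS}e_{SS}>0$, a contradiction. ∎

**Lemma 2.5.** *If $\Sigma$ is a block, then $\Sigma'=\bigcup_{S\in\Sigma}\mathcal O(S)$ is a union of blocks.*

*Proof.* Let $E$ be a nonsplit module of length two with composition factors $T\in\Sigma'$ and $T'$. By Lemma 2.4, there is $X\in\mathcal C$ with $(X\triangleright T)_\Sigma\ne0$. Put $M=(X\triangleright E)_\Sigma$.

Suppose that $T$ is the quotient of $E$. The composite $M\to X\triangleright E\to X\triangleright T$ is nonzero. So the adjoint map $X^\vee\triangleright M\to E$ remains nonzero after projection to $T$. As $E$ is nonsplit, this map is surjective.

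Suppose that $T$ is the submodule of $E$. The projection $X\triangleright E\to M$ is nonzero on $X\triangleright T$. So its adjoint $E\to X^\vee\triangleright M$ is nonzero on $T$, and hence injective.

In both cases $T'$ is a composition factor of $X^\vee\triangleright M$, so $T'\in\Sigma'$. ∎

## 3. Proof of Theorem 1.8

In this section $\mathrm{char}\,k=p>0$, and $q,q'$ denote powers of $p$.

Suppose that $R$ is generated by $m$ elements as a module over its center. Simple modules in one block have the same central character, so a block has at most $m$ elements. The rest of the section proves the converse.

**3.1. A Frobenius lemma.** We first extend Lemma 2.2 to PI algebras.

**Lemma 3.1.** *Let $R$ be an affine Noetherian PI algebra and let $\psi:R\to R'$ be a homomorphism. Suppose that $R'=\psi(R)[z]$ with $z$ central, and that $R'$ is a finitely generated $R$-module. If nonisomorphic simple $R'$-modules remain nonisomorphic over $R$, then $z^q\in\psi(R)$ for some $q$.*

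*Proof.* By Noetherian induction, we may assume that the lemma holds for all proper quotients of $R$.

Suppose that $z^q=\psi(r)+n$ with $n$ nilpotent. Since $z$ is central, $\psi(r)$ commutes with $n$. Hence $z^{qq'}=\psi(r^{q'})$ for large $q'$. We may therefore factor out the radical of $R'$ and assume that $R'$ is semiprime and nonzero. By the inductive assumption, we may also assume that $\psi$ is an inclusion. A nilpotent ideal of $R$ generates a nilpotent ideal of $R'$, so $R$ is semiprime.

By (P2), choose a central $c\ne0$ such that $R[c^{-1}]$ is Azumaya. Let $C$ be its center and put $C'=C[z]$. Then
$$R'[c^{-1}]=R[c^{-1}]\otimes_CC'.$$
The simple modules over these two Azumaya algebras correspond to the maximal ideals of $C$ and of $C'$. So the hypothesis and Lemma 2.2 give $z^q\in C$ for some $q$.

The subalgebra $R''=R[z^q]$ is a finitely generated $R$-module with $R''[c^{-1}]=R[c^{-1}]$. Thus, for large $n$, the ideal $I=c^nR''$ of $R''$ lies in $R$. It is nonzero because $R$ is semiprime. By (P4) for $R''\subseteq R'$, the extension $R/I\subseteq R''/I$ satisfies the hypothesis of the lemma. Induction gives $z^{qq'}\in R+I=R$. ∎

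**3.2. A finite equivalence relation.** Let $R$ be an affine Noetherian PI algebra whose blocks have at most $b$ elements, and let $N$ be its radical. Let $\widetilde R$ be the product of the trace rings of the minimal prime quotients of $R$. The natural map $\varphi:R\to\widetilde R$ has kernel $N$.

By (P3), $\widetilde R$ is finite over its center $k[Y]$, where $Y$ is reduced and affine. It is also generated as an $R$-module by finitely many central elements, say $m$ of them.

For $y\in Y$, put $F_y=\widetilde R/\mathfrak m_y\widetilde R$. Central elements become scalars in $F_y$, so $F_y$ is a finite dimensional quotient of $R$. Let $\mathrm{Irr}(y)$ be its set of simple modules, regarded as $R$-modules. These sets have two properties.

1. Each $\mathrm{Irr}(y)$ is nonempty and lies in one block of $R$. This follows from (P5).
2. Each simple $R$-module $S$ lies in $\mathrm{Irr}(y)$ for at least one and at most $m$ points $y$. The lower bound is (P4). The upper bound holds because $\widetilde R/(\mathrm{ann}\,S)\widetilde R$ has dimension at most $m(\dim S)^2$.

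Put $B_j=N^j/N^{j+1}$ for $j\ge0$. Only finitely many of these bimodules are nonzero, and each is finitely generated on both sides. Say that $B_j$ *joins* the simple modules $S$ and $S'$ if
$$(\mathrm{ann}\,S)B_j+B_j(\mathrm{ann}\,S')\ne B_j.$$
In particular, $B_0$ joins every simple module to itself.

**Lemma 3.2.** *If $B_j$ joins $S$ and $S'$, then $S$ and $S'$ lie in the same block.*

*Proof.* Put $I=N^j$ and $I'=(\mathrm{ann}\,S)I+I(\mathrm{ann}\,S')$. The bimodule $I/I'$ is nonzero and finite dimensional. By (P6), there is a left ideal $L$ of finite codimension with $L\cap I=I'$.

The ideal $J=\mathrm{ann}(R/L)$ satisfies $I'\subseteq J\subseteq L$. So $I/I'$ embeds as an ideal in the finite dimensional algebra $R/J$. The central idempotent of the block of $S$ in $R/J$ acts as the identity on this ideal from the left, hence also from the right. It therefore acts as the identity on $S'$. ∎

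Let $\Gamma_j\subseteq Y\times Y$ be the set of pairs $(y,y')$ such that $B_j$ joins a member of $\mathrm{Irr}(y)$ to a member of $\mathrm{Irr}(y')$.

**Lemma 3.3.** *The equivalence relation $\mathcal E$ generated by the sets $\Gamma_j$ is a finite correspondence.*

*Proof.* The $k[Y]\otimes k[Y]$-module $\widetilde R\otimes_RB_j\otimes_R\widetilde R$ is finitely generated over each of the two copies of $k[Y]$. Its support is therefore a finite correspondence. Its fiber at $(y,y')$ is $F_y\otimes_RB_j\otimes_RF_{y'}$. This fiber is nonzero exactly when it has a simple bimodule quotient, that is, when $(y,y')\in\Gamma_j$. So $\Gamma_j$ is a finite correspondence.

Let $\Gamma$ be the union of the $\Gamma_j$ and their transposes. It contains the diagonal. By Lemma 3.2 and properties 1 and 2, every class of $\mathcal E$ has at most $mb$ points. Hence $\mathcal E$ is the $mb$-fold composite of $\Gamma$. ∎

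**3.3. Construction of central elements.** By Theorem 2.1, there are functions $z_1,\dots,z_s\in k[Y]$, constant on the classes of $\mathcal E$, such that $k[Y]$ is finite over $k[z_1,\dots,z_s]$. Since $\Gamma_0\subseteq\mathcal E$, we can define
$$z_i(S)=z_i(y)\qquad\text{for any } y \text{ with } S\in\mathrm{Irr}(y).$$

Consider the subalgebra $\varphi(R)[z_i]\subseteq\widetilde R$, which is a finitely generated $R$-module. By (P4), each of its simple modules is restricted from $\widetilde R$. So $z_i$ acts on such a module by the scalar $z_i(S)$, where $S$ is the underlying $R$-module. Thus Lemma 3.1 applies. After replacing the $z_i$ by Frobenius powers, we may assume that $z_i=\varphi(r_i)$ with $r_i\in R$.

Now $D=k[z_1,\dots,z_s]$ is a central subalgebra of $R/N$. Since $R/N\subseteq\widetilde R$, the algebra $R/N$ is finite over $D$. So each $B_j$ is a finitely generated $D\otimes D$-module.

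At a closed point of its support, the fiber of $B_j$ is a nonzero finite dimensional bimodule. Hence that point is the pair of $D$-characters of two simple modules $S,S'$ joined by $B_j$. Since $\Gamma_j\subseteq\mathcal E$, we have $z_i(S)=z_i(S')$. By the Nullstellensatz, $z_i\otimes1-1\otimes z_i$ acts nilpotently on $B_j$.

It follows that $\mathrm{ad}\,r_i$ is nilpotent on each $B_j$, and hence on $R$. For large $q$,
$$\mathrm{ad}(r_i^q)=(\mathrm{ad}\,r_i)^q=0.$$
So $k[r_1^q,\dots,r_s^q]$ is central in $R$. Every $B_j$ is a finitely generated module over this subalgebra, and therefore so is $R$. This proves Theorem 1.8. ∎

## 4. Proof of Theorem 1.2

**4.1. Actions of tensor categories.** We prove a more general statement, which will be used again in Sections 5 and 6. For $z\in Z(R)$, let $z_M$ denote the action of $z$ on a module $M$.

**Proposition 4.1.** *Let $\mathrm{char}\,k=p>0$, and let $R$ be an affine Noetherian PI algebra with bounded blocks. Let a tensor category $\mathcal C$ with finitely many simple objects act on $R$-modules, and fix $X\in\mathcal C$. Then $R$ is finite over an affine central subalgebra $D$ such that*
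$$z_{X\triangleright M}=\mathrm{id}_X\triangleright z_M\qquad\text{for all } z\in D \text{ and all modules } M.$$

*Proof.* Let $\Lambda=R\oplus B_X$ be the split extension of $R$ in which $B_X$ is an ideal of square zero. It is PI. It is affine and Noetherian because $B_X$ is finitely generated on both sides. Its simple modules are those of $R$.

Consider a nonsplit extension $0\to T\to E\to S\to0$ of simple $\Lambda$-modules. If it splits over $R$, then $B_X$ acts nontrivially on $E$. This gives a nonzero map $B_X\otimes_RS\to T$, so $T\in\mathcal O(S)$. Otherwise $S$ and $T$ lie in the same block of $R$.

By Lemmas 2.4 and 2.5, each block of $\Lambda$ is therefore contained in one of the sets $\Sigma'$. These sets have bounded cardinality. By Theorem 1.8, $\Lambda$ is finite over its center, which is affine by (P5).

Let $D$ be the image of $Z(\Lambda)$ in $R$. Then $D$ is affine and central, and $R$ is finite over $D$. Each $z\in D$ satisfies $z\beta=\beta z$ for all $\beta\in B_X$. This is the required identity on $B_X\otimes_RM$. ∎

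**4.2. Hopf algebra actions.** Let $H$ and $A$ be as in Theorem 1.2. Then $A$ is Noetherian and PI, and it has bounded blocks.

The action of $H$ amounts to a left coaction $\rho:A\to K\otimes A$ of $K=(H^*)^{\mathrm{cop}}$, and $A^H=\{a:\rho(a)=1\otimes a\}$. The category $\mathrm{Rep}\,K$ acts on $A$-modules by $X\triangleright M=X\otimes M$, with $A$ acting through $\rho$.

Apply Proposition 4.1 to the regular module $X=K$. Evaluating its identity on $1\otimes1\in K\otimes A$ gives $\rho(z)=1\otimes z$ for all $z\in D$. Thus $D\subseteq Z(A)^H$. Since $A$ is a Noetherian $D$-module, both $Z(A)^H$ and $A^H$ are finite over $D$. All the assertions of Theorem 1.2 follow. ∎

## 5. Proof of Theorem 1.3

Until Subsection 5.4, the characteristic of $k$ is arbitrary.

**5.1. A graded Hilbert basis theorem.**

**Proposition 5.1.** *Let $R=\bigoplus_{n\ge0}R_n$ be an affine graded PI algebra with finite dimensional components, and put $R_+=\bigoplus_{n>0}R_n$. If the simple modules killed by $R_+$ form a union of blocks, then $R$ is Noetherian.*

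*Proof.* The hypothesis passes to graded quotients, and it is left-right symmetric by linear duality. We argue by induction on the classical Krull dimension. The minimal primes of $R$ are graded, and so is its radical $N$.

Let $\mathfrak p$ be a minimal prime. If $R_+\subseteq\mathfrak p$, then $R/\mathfrak p$ is finite dimensional. Otherwise, by (P2), $R/\mathfrak p$ has a nonzero homogeneous central element $c$ of positive degree. The quotient by $c$ has smaller dimension, so it is Noetherian. The graded Hilbert basis argument [ATV, Lemma 8.2] then shows that $R/\mathfrak p$ is Noetherian. Hence $R/N$ is Noetherian.

The right ideal $R_+$ is finitely generated. So $R_+/R_+N$ is a finitely generated right $R/N$-module, and so is its submodule
$$M=(N\cap R_+)/R_+N.$$
We claim that $R_+$ kills every simple subquotient $T$ of $M$.

By (P6), there is a right ideal $L$ of finite codimension, with $R_+N\subseteq L\subseteq R_+$, such that $T$ is a subquotient of the image of $N$ in $R/L$. Put $\overline R=R/\mathrm{ann}(R/L)$. By the hypothesis on blocks, $\overline R=\overline R'\times\overline R''$, where the image of $R_+$ is nilpotent in $\overline R'$ and is all of $\overline R''$. Since $R_+N$ vanishes in $\overline R$, the image of $N$ lies in $\overline R'$. This proves the claim.

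By (P6), $R/\mathrm{ann}\,M$ embeds in a finite sum of copies of $M$. So $R_+$ kills all its simple modules, and by (P1) a power of $R_+$ kills $M$. Hence $M$ is finite dimensional, and so is $N/R_+N$.

By the graded Nakayama lemma, $N$ is a finitely generated left ideal. Then each $N^j/N^{j+1}$ is a finitely generated left $R/N$-module, so $R$ is left Noetherian. By symmetry it is also right Noetherian. ∎

**5.2. A PI algebra attached to a commutative algebra.** Let $\mathcal C$ and $A$ be as in Theorem 1.3, and let $P$ be a projective generator of $\mathcal C$. We work with right $A$-modules in $\mathcal C^{\mathrm{ind}}$. The module $P\otimes A$ is a compact projective generator. So $M\mapsto\mathrm{Hom}(P,M)$ is an equivalence from $A$-modules to left modules over
$$R(A)=\mathrm{End}_A(P\otimes A)^{\mathrm{op}},$$
whose underlying space is $\mathrm{Hom}(P,P\otimes A)$. Through this equivalence, $\mathcal C$ acts on $R(A)$-modules by $X\triangleright M=X\otimes M$. A surjection of algebras $A'\to A$ induces a surjection $R(A')\to R(A)$.

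Let $V\subseteq A$ be a generating subobject of finite length that contains the unit. Then $A$ is a quotient of the commutative algebra $\bigoplus_nV^nt^n\subseteq A[t]$. So in proving that $R(A)$ is affine or Noetherian, we may assume that $A$ is graded, with $A_0=\mathbf 1$, and is generated by $A_1\in\mathcal C$. We call this the *graded case*. In that case $R(A)$ is graded by the finite dimensional spaces $\mathrm{Hom}(P,P\otimes A_n)$.

**Lemma 5.2.** *The algebra $R(A)$ is affine and PI.*

*Proof.* In the graded case, choose a surjection $P^{\oplus r}\to P\otimes A_1$. By projectivity, every map $P\to P\otimes A_n$ lifts through the surjections
$$(P\otimes A_{n-1})^{\oplus r}\to P\otimes A_1\otimes A_{n-1}\to P\otimes A_n.$$
This writes it as a sum of products of elements of degrees $1$ and $n-1$. So $R(A)$ is affine.

For the polynomial identity we use a counting argument in the style of Regev [Re]. Put $U=P^\vee\otimes P$, so that $\mathrm{Hom}(P,P\otimes A)=\mathrm{Hom}(U,A)$. Let $u_n:P\to P\otimes U^{\otimes n}$ be the $n$-fold iterate of the unit of this adjunction, and let $m_n:A^{\otimes n}\to A$ be the multiplication. If $f_i\in\mathrm{End}_A(P\otimes A)$ corresponds to $\phi_i:U\to A$, then $f_1\cdots f_n$ corresponds to $\Phi\circ u_n$, where
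$$\Phi=\mathrm{id}_P\otimes\big(m_n\circ(\phi_1\otimes\cdots\otimes\phi_n)\big).$$

For each permutation $\sigma$, fix a braid $\beta_\sigma$ that rearranges the order $\sigma(1),\dots,\sigma(n)$ into $1,\dots,n$. The braiding is natural and $m_n$ is invariant under braids. Hence $f_{\sigma(1)}\cdots f_{\sigma(n)}$ corresponds to $\Phi\circ w_\sigma$, where
$$w_\sigma=(\mathrm{id}_P\otimes\beta_\sigma)\circ u_n\in\mathrm{Hom}(P,P\otimes U^{\otimes n}).$$
The elements $w_\sigma$ do not depend on the $f_i$.

The dimension of this Hom space grows at most exponentially in $n$, since length is bounded by Frobenius–Perron dimension. So for large $n$ the $n!$ elements $w_\sigma$ are linearly dependent. Any dependence among them is a multilinear identity for $\mathrm{End}_A(P\otimes A)$. ∎

**Lemma 5.3.** *Every block of $R(A)$ is contained in an orbit. In particular, $R(A)$ has bounded blocks.*

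*Proof.* Let $S$ and $T$ be simple $A$-modules in different orbits. By (P1), they have finite length as objects of $\mathcal C^{\mathrm{ind}}$. Let $I,J\subseteq A$ be their annihilators.

The action on $S$ gives an embedding of $A$-modules $A/I\to S^\vee\otimes S$. So the composition factors of $A/I$ lie in $\mathcal O(S)$. Likewise, those of $A/J$ lie in $\mathcal O(T)$. By Lemma 2.4, $I+J=A$. Since $A$ is commutative, $IJ=JI$.

Let $0\to T\to E\to S\to0$ be an extension. Then $T=TI\subseteq EI\subseteq T$, so $EI=T$. Also $EJI=EIJ=0$. Thus $EI\cap EJ$ is killed by both $I$ and $J$, and is zero. Hence $E=T\oplus EJ$ and the extension splits. ∎

**5.3. Proof of Theorem 1.3(a).** Consider the graded case. The ideal $R(A)_+$ kills a module exactly when $A_+$ does, because $P$ is a generator. The modules killed by $A_+$ are stable under $\mathcal C$. So the simple ones form a union of orbits and, by Lemma 5.3, a union of blocks.

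By Lemma 5.2 and Proposition 5.1, $R(A)$ is Noetherian. Passing to quotients gives the same conclusion for every $A$. Finitely generated $A$-modules correspond to finitely generated $R(A)$-modules, so they are Noetherian. ∎

**5.4. Proof of Theorem 1.3(b).** Now let $\mathrm{char}\,k=p>0$. We have shown that $R(A)$ satisfies the hypotheses of Proposition 4.1. Apply it with $X=P$.

For $z\in D$ we obtain $z_{P\otimes A}=\mathrm{id}_P\otimes z_A$. The left side is $z$ itself, while $z_A\in\mathrm{End}_A(A)=A^{\mathrm{inv}}$. So $D$ lies in the image of the natural embedding $A^{\mathrm{inv}}\to R(A)$. We regard it as an affine subalgebra of $A^{\mathrm{inv}}$.

Thus $R(A)=\mathrm{Hom}(U,A)$ is a finitely generated $D$-module. The object $U$ is projective. It is a generator, because $\mathrm{Hom}(U,L)=\mathrm{Hom}(P,P\otimes L)\ne0$ for every simple $L$. So the images of finitely many maps $U\to A$ generate $A$ over $D$.

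Finally, a surjection $U\to\mathbf 1$ embeds $A^{\mathrm{inv}}$ in $\mathrm{Hom}(U,A)$. Hence $A^{\mathrm{inv}}$ is finite over $D$, and is therefore affine. ∎

## 6. Proof of Theorem 1.6

Let $k=\overline{\mathbb F}_p$ and let $H$ be a Noetherian PI Hopf algebra. By [HTWZ], a Noetherian Hopf algebra with no free subalgebra of rank two is affine. So $H$ is affine. Its antipode is bijective [Sk2], so its finite dimensional modules form a tensor category.

**6.1. Tensor powers.** The following proposition is the main place where the choice of base field matters.

**Proposition 6.1.** *Let $V$ be a finite dimensional $H$-module. Only finitely many simple modules occur as composition factors of the modules $V^{\otimes n}$, $n\ge0$.*

*Proof.* *Step 1: fields of definition.* Take $\Omega$ as in Subsection 2.2. By (P1), the simple $H\otimes\Omega$-modules correspond to pairs consisting of a prime $\mathfrak p\subset H$ and a $k$-embedding $Z_{\mathfrak p}\to\Omega$. For a simple module $S$, let $\langle S\rangle$ be the algebraic closure of the image of this embedding. It is the smallest algebraically closed field over which $S$ is defined, and it is unchanged by taking duals.

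Let $d$ be the largest transcendence degree of these fields. It is attained only at minimal primes, hence at finitely many primes.

If $U$ is a composition factor of $S\otimes T$, then $\langle U\rangle$ is algebraic over $\langle S\rangle\langle T\rangle$. If $U$ is a submodule, then by adjunction $T$ is a composition factor of $S^\vee\otimes U$, and $S$ is a composition factor of $U\otimes T^\vee$. In that case the three fields are collinear.

*Step 2: an algebraic group.* Choose simple modules $S,T,W$ whose fields are independent and of transcendence degree $d$. Choose simple submodules $U\subseteq S\otimes T$ and $W''\subseteq U\otimes W$. As a simple submodule of $S\otimes(T\otimes W)$, the module $W''$ embeds in $S\otimes W'$ for some composition factor $W'$ of $T\otimes W$.

By Step 1, the triples $(S,T,U)$, $(U,W,W'')$ and $(S,W',W'')$ have collinear fields. It follows that $\langle W\rangle$ is algebraic over the fields of $S,T,W'$, and that $\langle T\rangle$ is algebraic over the fields of $S,W,W'$. Since $\langle S\rangle$ is independent of the fields of $T,W,W'$ taken together, it can be omitted in both statements. So $(T,W,W')$ also has collinear fields.

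Theorem 2.3 now gives an algebraic group $G$ over $k$ and points $g,h\in G(\Omega)$ with
$$\langle S\rangle=\overline{k(g)},\qquad\langle T\rangle=\overline{k(h)},\qquad\langle U\rangle=\overline{k(gh)}.$$
The fields $\langle S\rangle$ and $\langle U\rangle$ are independent, so their intersection is $k$.

*Step 3: a group of field automorphisms.* Let $\mathcal P$ be the set of pairs $(S',U')$ of simple modules such that $\langle S'\rangle=\langle S\rangle$, $\langle U'\rangle=\langle U\rangle$, and $U'$ is a composition factor of $S'\otimes T$. Let $\mathcal G$ be the group of automorphisms of $\Omega$ that fix $\langle T\rangle$ pointwise and map each of $\langle S\rangle$ and $\langle U\rangle$ onto itself. This group acts on $\mathcal P$.

The action has finitely many orbits. Indeed, there are finitely many choices for the prime attached to $S'$. Two embeddings of $Z_{\mathfrak p}$ whose images are independent of $\langle T\rangle$ are conjugate over $\langle T\rangle$, because $k$ is algebraically closed. For each $S'$ there are finitely many choices of $U'$. Finally, any automorphism over $\langle T\rangle$ that carries one member of $\mathcal P$ to another belongs to $\mathcal G$.

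For $\sigma\in\mathcal G$ we have $\sigma(h)=h$, so
$$\gamma(\sigma):=\sigma(g)g^{-1}=\sigma(gh)(gh)^{-1}.$$
This point is rational over both $\langle S\rangle$ and $\langle U\rangle$, so it lies in $G(k)$. Hence $\gamma:\mathcal G\to G(k)$ is an antihomomorphism. Its kernel fixes $g$ and $gh$, and therefore has finite orbits on $\mathcal P$.

Since $k=\overline{\mathbb F}_p$, every finitely generated subgroup of $G(k)$ is finite. Consequently, every finitely generated subgroup of $\mathcal G$ has finite orbits on $\mathcal P$.

*Step 4: a directed graph.* Draw an arrow $(S',U')\to(S'',U'')$ in $\mathcal P$ whenever $S''$ is a composition factor of $V\otimes S'$. The resulting graph is $\mathcal G$-invariant, and finitely many arrows leave each vertex.

Choose a finite set $\Pi\subseteq\mathcal P$ that meets every orbit and contains all pairs with first entry $S$. For each arrow starting in $\Pi$, choose $\sigma\in\mathcal G$ such that its endpoint lies in $\sigma\Pi$. These finitely many elements generate a subgroup $\mathcal G_1$. Every path starting in $\Pi$ stays in $\mathcal G_1\Pi$, which is finite by Step 3.

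*Step 5: conclusion.* Let $L$ be a composition factor of $V^{\otimes n}$, with scalars extended to $\Omega$. Choose a simple submodule $S_n\subseteq L\otimes S$. It is a composition factor of $V^{\otimes n}\otimes S$. So there are simple modules $S=S_0,S_1,\dots,S_n$ such that $S_{i+1}$ is a composition factor of $V\otimes S_i$.

The fields $\langle S_i\rangle$ form a decreasing chain. On the other hand, $S$ is a composition factor of $L^\vee\otimes S_n$, so $\langle S\rangle\subseteq\langle S_n\rangle$. Thus all these fields equal $\langle S\rangle$.

Next, $U$ is a composition factor of $L^\vee\otimes S_n\otimes T$. So it is a composition factor of $L^\vee\otimes U_n$ for some composition factor $U_n$ of $S_n\otimes T$. Working backwards, choose composition factors $U_i$ of $S_i\otimes T$ such that $U_{i+1}$ is a composition factor of $V\otimes U_i$. Then
$$\langle U\rangle\subseteq\langle U_n\rangle\subseteq\cdots\subseteq\langle U_0\rangle.$$
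Equality holds throughout, since $\langle U\rangle$ has the maximal transcendence degree $d$.

The pairs $(S_i,U_i)$ therefore form a path in $\mathcal P$ starting in $\Pi$. By Step 4, $S_n$ belongs to a finite set that does not depend on $L$ or $n$. Since $L$ is a composition factor of $S_n\otimes S^\vee$, there are only finitely many possibilities for $L$. ∎

**6.2. Bounded blocks.** We first note that every finite dimensional module is a direct summand of a self-dual one. Choose finitely many generators of $H$ and express their antipodes as polynomials in them. Let $\mathbb F_q$ contain the coefficients of these polynomials and the matrix entries of the generators on the given module. Then all its iterated duals are given by matrices of the same size over $\mathbb F_q$. So they form a finite cycle of isomorphism classes, and their sum is self-dual.

By (P7), we can thus choose a self-dual module $V$ that contains every simple $L$ with $\mathrm{Ext}^1_H(k,L)\neq0$. Let $\Sigma$ be the set of composition factors of the tensor powers of $V$. It is finite by Proposition 6.1, and it is stable under duality.

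The finite dimensional modules with composition factors in $\Sigma$ form a tensor category $\mathcal C$ with finitely many simple objects. It acts on $H$-modules by $X\triangleright M=X\otimes M$, and $\mathcal O(k)=\Sigma$.

**Lemma 6.2.** *Every block of $H$ is contained in an orbit of $\mathcal C$.*

*Proof.* We first show that $\Sigma$ is a union of blocks. Let $S\in\Sigma$ and let $L\notin\Sigma$ be simple. The composition factors of $S^\vee\otimes L$ lie in $\mathcal O(L)$, which is disjoint from $\Sigma$ by Lemma 2.4. By the choice of $V$,
$$\mathrm{Ext}^1_H(S,L)=\mathrm{Ext}^1_H(k,S^\vee\otimes L)=0.$$
Applying this to the duals gives $\mathrm{Ext}^1_H(L,S)=0$.

Now let $0\to T'\to E\to T\to0$ be any nonsplit extension of simple modules, and put $M=(E\otimes T^\vee)_\Sigma$. The map $M\to T\otimes T^\vee$ is nonzero, because $T\otimes T^\vee$ contains $k$. So the adjoint map $M\otimes T\to E$ remains nonzero after projection to $T$, and hence is surjective. Since $M\in\mathcal C$, we conclude that $T'\in\mathcal O(T)$. ∎

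**6.3. End of the proof.** By Lemma 6.2, $H$ has bounded blocks. So Theorem 1.8 gives (a).

Brown and Zhang [BZ] proved that some power of the antipode is inner in any Noetherian Hopf algebra that is finite over its center. This gives (b).

For (c), enlarge $V$ so that it contains the given module, and apply Proposition 4.1 with $X=V$. By induction on $n$, each $z\in D$ acts on $V^{\otimes n}$ by the scalar $\varepsilon(z)$. Since $H$ is finite over $D$, the ideal
$$J=\bigcap_{n\ge0}\mathrm{ann}\,V^{\otimes n}$$
has finite codimension. It is a Hopf ideal, because the family of modules $V^{\otimes n}$ contains $k$ and is closed under tensor products and duals. The given module factors through $H/J$. This proves Theorem 1.6. ∎
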